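\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}} \def\C{\mathbb{C}} \def\P{{\bf P}}
\def\Qpb{\overline{\Q}_p}
\def\Fil{\mathrm{Fil}} \def\Fl{\mathrm{Fl}} \def\gr{\mathrm{gr}}
\def\GL{\mathrm{GL}} \def\SL{\mathrm{SL}} \def\SO{\mathrm{SO}} \def\Sp{\mathrm{Sp}}
\def\codim{\mathop{\mathrm{codim}}\nolimits}
\def\Res{\mathop{\mathrm{Res}}\nolimits}
\def\Dcr{D_{\mathrm{cris}}} \def\cC{{\cal C}} \def\cG{{\cal G}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title{Forms of squarefree discriminant and the Shafarevich conjecture
for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Integral quadratic forms of given rank and given non-zero discriminant fall
into finitely many classes, and the same is expected of forms of any degree.
For a form $F$ of degree $d$ in $n+1$ variables, let $X_F\subset\P^n$ be its
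zero locus and $\Delta(F)$ its discriminant, normalized to be a primitive
integral polynomial in the coefficients. The primes dividing $\Delta(F)$ are
those at which $X_F$ has singular reduction. The expected finiteness would
follow from the Shafarevich conjecture for hypersurfaces \cite{JL}: only
finitely many hypersurfaces of given dimension and degree over a number field
have good reduction outside a given finite set of primes.

For $d\geq3$ the conjecture is known only in small dimension. Binary forms
were treated by Birch and Merriman \cite{BM}. The other known cases, among
them plane curves, hypersurfaces of Hodge level at most one, quartic and
sextic surfaces, and cubic fourfolds \cite{An2,JL,JL2}, can be reduced to
Faltings' theorem on abelian varieties \cite{Fa}. For large $n$ and $d$,
Lawrence and Venkatesh \cite{LV} proved that the hypersurfaces over $\Z[1/S]$
are not Zariski dense in their parameter space. Baldi, Klingler and Ullmo
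\cite{BKU} showed that all but finitely many lie in a proper closed subset
independent of $S$, and Ellenberg, Lawrence and Venkatesh \cite{ELV} bounded
the number of those of height at most $B$ by $O(B^\epsilon)$. To reach
finiteness one has to treat every subvariety of the parameter space, whatever
its monodromy. Lawrence and Sawin \cite{LS} did this for hypersurfaces in an
abelian variety by twisting with characters of its fundamental group, but
$\P^n$ has no such characters.

We prove here a finiteness theorem that applies in arbitrarily large
dimension. Assume throughout that
$$d\geq 3,\qquad d\mid n+1,\qquad (n+1)(d-2)\geq 14d. \eqno(*)$$
The last inequality excludes only finitely many of the pairs satisfying the
first two conditions. Thus $(*)$ covers Calabi--Yau hypersurfaces of every
dimension at least $14$, and cubic forms in $42,45,48,\ldots$ variables.

\begin{thm}
Let $D$ be a squarefree integer with a prime factor greater than $n$. The
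integral forms of degree $d$ in $n+1$ variables with discriminant $D$ fall
into finitely many $\GL_{n+1}(\Z)$-classes.
\end{thm}

For given $n$, this includes all but finitely many squarefree $D$. It is a
consequence of a stronger statement. Call a hypersurface {\em nodal} if it has
exactly one singular point, and that point is a non-degenerate double point.

\begin{thm}
Let $S$ be a finite set of primes and let $q\in S$, $q>n$. Let $\Sigma$ be the
set of integral forms $F$ of degree $d$ in $n+1$ variables such that $X_F$ is
smooth modulo every prime outside $S$, smooth or nodal modulo every prime in
$S$, and $v_q(\Delta(F))=1$. Then $\Sigma$ is contained in finitely many
$\GL_{n+1}(\C)$-orbits.
\end{thm}

The forms that are neither smooth nor nodal have codimension at least two, so
by Ekedahl's sieve \cite{Ek} a positive proportion of all integral forms
satisfy these hypotheses for some $S$ and $q$. We do not prove the full
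conjecture. The restrictions on $(n,d)$, on the reduction, and on the ground
field are all used, and the result is not effective.

The proof runs as follows. Let $Z$ be a component of the Zariski closure of
$\Sigma$, and suppose that it is not contained in one orbit. We know nothing
about the degenerate members of this family over $\C$. However, the members
in $\Sigma$ acquire a node modulo $q$, and the resulting Picard--Lefschetz
transformation normalizes the geometric monodromy group of $Z$. Since
$d\mid n+1$, the last step of the Hodge filtration is a line. We compute its
$q$-adic period on the vanishing cycle and find that it is not zero. It
follows that this line generates a summand $W$ of the cohomology over $Z$ with
full orthogonal or symplectic monodromy.

The rank of $W$ is unknown, and its Hodge numbers may be very unequal, so the
numerical criteria of \cite{LV} and \cite{LS} cannot be checked. What we can
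show is that each Hodge number of $W$, other than the two extreme ones, is at
least the rank $m$ of its period map. Now take a suitable good prime $p$. The
Hodge filtrations attached to the points of $\Sigma$ in a small $p$-adic disc
lie in finitely many fibers of a quotient map in the sense of invariant
theory, whether or not the Galois representations are semisimple. Such a fiber
exceeds the unstable locus in dimension by at most one, and we prove that the
unstable locus has codimension greater than $m$. The Ax--Schanuel theorem of
Bakker and Tsimerman \cite{BT} then shows that $\Sigma$ is not dense in $Z$, a
contradiction.

The technique of trapping integral points in the inverse image of an algebraic
subvariety under a transcendental $p$-adic map is that of Chabauty and of Kim
\cite{Ki}. We use it in the form given by Lawrence and Venkatesh, to whom we
also owe the use of purity on subrepresentations and the idea of choosing $p$
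to make the centralizer of Frobenius small. Hall \cite{Ha} used a transvection
coming from inertia to force large Galois image for abelian varieties, and
Mieda \cite{Mi} proved a $p$-adic Picard--Lefschetz formula. Khelifa \cite{Kh}
obtained bounds on the dimension of period images from functional
transcendence. The count in section 1 is modeled on the stratification of an
unstable locus by maximal destabilizing subobjects \cite{Kir}.

\section{Unstable filtrations}

This section is linear algebra over an algebraically closed field of
characteristic zero. Fix $r\geq7$ with $2r\in\Z$, and let indices run over
$-r,-r+1,\ldots,r$. Let $W$ be a vector space with a non-degenerate bilinear
form. If $r\in\Z$ the form is symmetric and we put $G=\SO(W)$, $\epsilon=-1$.
Otherwise it is alternating and we put $G=\Sp(W)$, $\epsilon=1$. Fix a grading
$W=\bigoplus W_i$ with $W_i\perp W_j$ unless $i+j=0$. Put $h_i=\dim W_i$, and
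assume that for some integer $m\geq1$
\begin{equation}\label{hodge}
h_r=h_{-r}=1,\qquad h_i\geq m\quad\mbox{for } |i|<r.
\end{equation}
Let $\Fl$ be the variety of decreasing filtrations $\Fil$ of $W$ with
$\dim\gr^iW=h_i$ and $(\Fil^i)^\perp=\Fil^{1-i}$. It is projective and
homogeneous under $G$. The filtrations need not respect the grading. A
filtration induces one on every subspace $A$, and we put
$$\deg A=\sum_i i\,\dim\gr^iA.$$
We call $\Fil$ {\em unstable} if some graded subspace of $W$ has positive
degree.

\begin{prop}\label{unstable}
The unstable filtrations have codimension greater than $m$ in $\Fl$.
\end{prop}

We first reduce to a single step of the filtration. For a totally isotropic
subspace $P$, put
$$e_P(A)=\dim(A\cap P)+\dim(A\cap P^\perp)-\dim A.$$
One has $e_P(A^\perp)=e_P(A)$ and
$e_P(A+A')+e_P(A\cap A')\geq e_P(A)+e_P(A')$. Call a graded subspace
{\em $P$-extremal} if it maximizes $e_P$ among all graded subspaces. The
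$P$-extremal subspaces are therefore closed under intersection and under
$A\mapsto A^\perp$.

\begin{lem}\label{step}
Let $\Fil$ be unstable. There are a step $P=\Fil^i$ with $0<i<r$ and a
non-zero totally isotropic graded subspace $A$ for which one of the following
holds.

(0) $A$ is the smallest $P$-extremal subspace, and $e_P(A)\geq1$.

(1) $A$ is the smallest $P$-extremal subspace containing $\Fil^r$, and
$e_P(A)=0$.
\end{lem}
{\em Proof.} For $i>0$ write $e_i=e_{\Fil^i}$. Then
$e_i(A)=\sum_{j\geq i}(\dim\gr^jA-\dim\gr^{-j}A)$, so that
$\deg=\sum_{i>0}c_ie_i$, where $c_{1/2}=1/2$ and all other $c_i$ are $1$.

If some $e_i$ with $0<i<r$ is positive on a graded subspace, let $A$ be the
smallest $\Fil^i$-extremal subspace. It is contained in $A^\perp$, and we are
in case (0).

Otherwise take a graded $B$ of positive degree. Since $e_r(B)\leq1$ and the
other $e_i(B)$ are at most $0$, we must have $e_r(B)=1$ and $e_{r-1}(B)=0$.
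The first equality says that $\Fil^r\subset B\cap B^\perp$. The second says
that $B$ and $B^\perp$ are $\Fil^{r-1}$-extremal. The smallest
$\Fil^{r-1}$-extremal subspace containing $\Fil^r$ therefore lies in
$B\cap B^\perp$, and we are in case (1). $\Box$

\medskip
Let $\eta\in\{0,1\}$ be the number of the case, and define integers by
$$x=\dim(A\cap P),\quad x+y=\dim(A\cap P^\perp),\quad x+y+z=\dim A,\quad
u=x+y+\eta.$$
Since $e_P(A)=x-z$, we have $z\leq x-1$ if $\eta=0$ and $z=x$ if $\eta=1$. In
both cases
\begin{equation}\label{size}
\dim A\leq x+u-1\leq 2u-1,\qquad x+2y+z\leq 2u-1.
\end{equation}
Put $f=\dim P\geq m$ and $V=A^\perp/A$. The image of $P\cap A^\perp$ in $V$ is
totally isotropic of dimension $k_1=f-x-z$. Put
$$k_0=\dim V-2k_1=\dim W-2f-2y\geq0.$$
Finally, let $a_i=\dim A_i$ and $v_i=\dim V_i=h_i-a_i-a_{-i}$ be the
dimensions of the pieces for the fixed grading.

\begin{lem}\label{tests}
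We have $a_i\leq x$, $a_i+a_j\leq u$ for $i\neq j$, and $v_i\leq k_0+k_1$.
\end{lem}
{\em Proof.} Replace $A_i$ by the projection of $A\cap P$ to $A_i$. The new
graded subspace still contains $A\cap P$, and its image in $W/P^\perp$ is no
larger, so $e_P$ does not decrease. By minimality the projection is onto,
whence $a_i\leq x$.

Suppose $a_i+a_j>u$. Then there is a non-zero linear form
$\lambda=\lambda_i+\lambda_j$ on $A$, with $\lambda_i\in A_i^*$ and
$\lambda_j\in A_j^*$, such that $\lambda$ kills $A\cap P^\perp$ and, if
$\eta=1$, $\lambda_i$ kills $\Fil^r$. The graded subspace
$A'=\ker\lambda_i\cap\ker\lambda_j$ contains $\Fil^r$ if $\eta=1$. If one of
$\lambda_i,\lambda_j$ is zero, then $A'\supset A\cap P^\perp$. If neither is,
then $A'$ has codimension two in $A$, while its intersections with $P$ and
$P^\perp$ each lose at most one dimension, because $\lambda_i=-\lambda_j$
there. Either way $e_P(A')\geq e_P(A)$, contrary to the choice of $A$.

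If $v_i>k_0+k_1=\dim V-k_1$, some vector of $P\cap A^\perp$ maps to a non-zero
element of $V_i$. Adjoining it to $A$ gives a graded subspace on which $e_P$
is larger, which is impossible. $\Box$

\medskip
{\em Proof of Proposition \ref{unstable}.} There are finitely many
possibilities for the index of $P$, for $\eta$, and for the integers above.
Fix them, and put $\theta_i=v_i+a_{-i}/2$.

The totally isotropic graded subspaces with dimensions $a_i$ form a variety of
dimension at most $\sum a_i\theta_i$. Indeed, a pair of indices $\pm i\neq0$
contributes $(a_i+a_{-i})v_i+a_ia_{-i}$, and the index $0$ contributes
$a_0v_0+a_0(a_0-1)/2$.

Now fix $A$. The totally isotropic $P$ with the given $x,y,z$ form finitely
many orbits of the stabilizer of $A$ in $G$. The conormal space to an orbit is
the intersection of the nilradicals of the Lie algebras stabilizing $A$ and
$P$. Choose a maximal torus stabilizing both. The first nilradical is then
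isomorphic to the sum of $A\otimes V$ and $\wedge^2A$ (if $\epsilon=-1$) or
$\mathrm{Sym}^2A$ (if $\epsilon=1$). Give $P$, $P^\perp/P$, $W/P^\perp$ the
weights $1,0,-1$. The intersection is the part of positive weight, of
dimension
$$x(k_0+k_1)+yk_1+xy+x(x+\epsilon)/2.$$
If $\eta=1$, the requirement $\Fil^r\subset A\cap P$ imposes $f-x=k_1+x$
further conditions. In both cases the total is $K_1u+K_0x$, where
$$K_1=k_1+\frac x2,\qquad K_0=k_0+\frac{u-x+\epsilon}2.$$
So it suffices to prove that
$$c:=K_1u+K_0x-\sum_ia_i\theta_i>m.$$

We have $K_1\geq f/4\geq m/4$, since $f\leq k_1+2x$. Also $K_0\geq0$. This is
clear if $\epsilon=1$, and if $\epsilon=-1$ it follows from
$k_0+2y=\dim P^\perp/P\geq h_0\geq1$. By (\ref{size}),
$$\sum_i\theta_i=2k_1+k_0+\frac12\dim A\leq 2K_1+K_0.$$
Let $a'=a_j$ be the largest of the $a_i$, and let $a''$ be the largest with
$i\neq j$. Put $\alpha=u-a'-a''$ and $\beta=a'-a''$. The last inequality gives
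\begin{equation}\label{slack}
c\geq K_1\alpha+K_0(x-a')+(K_0+K_1-\theta_j)\beta
+\sum_{i\neq j}(a''-a_i)\theta_i .
\end{equation}
By Lemma \ref{tests}, $\alpha\geq0$ and $x-a'\geq0$. We estimate the last two
terms.

There are at least seven indices $i$ with $-r<i\leq0$, and
$f\leq\sum_{i>0}h_i$. Hence $\dim W-f-h_j\geq 6m+1$ by (\ref{hodge}). On the
other hand, by (\ref{size}) and Lemma \ref{tests},
\begin{align*}
\dim W-f-h_j-1&=(k_0+k_1-v_j)+(x+2y+z-1)-a_j-a_{-j}\\
&\leq (k_0+k_1-v_j)+2(u-1-a_{-j})\\
&\leq 4(k_0+k_1-v_j)+2(u+\epsilon-a_{-j})\;=\;4(K_0+K_1-\theta_j).
\end{align*}
Thus $K_0+K_1-\theta_j\geq 3m/2$.

Let $J$ be the set of $i\neq\pm j$ with $|i|<r$. It is symmetric and has at
least $11$ elements. For $i\in J$ we have $\theta_i+\theta_{-i}\geq
h_i/2\geq m/2$ and $\theta_i-\theta_{-i}=(a_{-i}-a_i)/2$. So in each pair
$\pm i$ the larger value of $\theta_i$ goes with the larger value of
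$a''-a_i$, and the last term of (\ref{slack}) is at least $m\tau/4$, where
$\tau=\sum_{i\in J}(a''-a_i)\geq0$. By (\ref{size}),
$$\tau\geq 11a''-(2u-1-a')=8a''+1-2\alpha-\beta.$$
Using only $m\tau/8$, we get
$$c\geq\frac m4\alpha+\frac{3m}2\beta+\frac m8(8a''+1-2\alpha-\beta)
=m\Big(a''+\frac{11}8\beta+\frac18\Big).$$
This exceeds $m$, because $a''+\beta=a'\geq1$. $\Box$

\begin{prop}\label{fiber}
Fix a vector space $M$ with a grading and a filtration. Let $Y_M\subset\Fl$ be
the set of filtrations for which $W$ has a flag of graded subspaces of degree
zero such that the direct sum of the successive quotients, with its grading
and filtration, is isomorphic to $M$. The Zariski closure of $Y_M$ has
codimension at least $m$.
\end{prop}
{\em Proof.} We may assume that $M$ is the graded space $W$ with some
filtration $\Fil_*$ having the dimensions $h_i$, not necessarily self-dual.
Represent any such filtration by a generator of the line
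$\bigotimes_i\det\Fil^i$ in $\bigotimes_i\wedge^{\dim\Fil^i}W$, its Pl\"ucker
vector. Let $L\subset\SL(W)$ be the reductive group preserving the grading.

A cocharacter $\lambda$ of $L$ defines graded subspaces $A^{\geq k}$, the sums
of its weight spaces of weight at least $k$. The lowest weight of $\lambda$
occurring in the Pl\"ucker vector is $\sum_k\deg A^{\geq k}$. By the
Hilbert--Mumford criterion, a filtration on which all homogeneous
$L$-invariants of positive degree vanish is therefore unstable.

For $\Fil\in Y_M$, choose $\lambda$ splitting the given flag. The lowest
weight is then zero, so under $\lambda$ the Pl\"ucker vector tends to that of
the direct sum of the quotients. Hence the $L$-invariants take the same values
on suitably scaled Pl\"ucker vectors of $\Fil$ and $\Fil_*$.

If they all vanish at $\Fil_*$, apply Proposition \ref{unstable}. Otherwise
choose a homogeneous invariant $g$ of positive degree with $g(\Fil_*)\neq0$.
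Every other such invariant $g'$ satisfies a relation
$g'^{\,\deg g}=\mathrm{const}\cdot g^{\deg g'}$ on $Y_M$, and so on its
closure. The section of the projective variety $\overline{Y}_M$ by $g=0$
therefore consists of unstable filtrations. A hypersurface section lowers the
dimension by at most one, so Proposition \ref{unstable} gives the result for
components of positive dimension. Points have codimension
$\dim\Fl\geq\dim W-2>m$. $\Box$

\section{The period of a vanishing cycle}

Put
$$s=\frac{n+1}d,\qquad r=\frac{n+1}2-s.$$
By $(*)$, $s$ is an integer and $r\geq7$. For smooth $X_F$, let $H_F$ be the
primitive part of $H^{n-1}_{DR}(X_F)$. We shift the indices of its Hodge
filtration by $(n-1)/2$ so that they are symmetric about zero. By Griffiths
\cite{Gr}, they then run from $-r$ to $r$, and $\Fil^r$ is the line spanned by
$$\omega=\Res\,\frac{\Omega}{F^s},$$
where $\Omega$ is the standard generator of $\Omega^n_{\P^n}(n+1)$. Moreover,
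the Gauss--Manin derivative of $\omega$ in the direction of a form $F'$ lies
in $\Fil^r$ only if $F'$ is in the Jacobian ideal of $F$, that is, only if
$F'$ is tangent to the $\GL_{n+1}$-orbit of $F$.

We need the following results on bad reduction.

\smallskip
(a) One has $v_q(\Delta(F))=1$ if and only if the hypersurface over $\Z_q$ is
regular and its special fiber is nodal \cite{PS}.

(b) If $X_F$ is nodal modulo a prime $q$ and $\ell\neq q$, the specialization
map into $H^{n-1}(X_{F,\overline{\Q}},\Q_\ell)$ has cokernel of dimension at
most one (\cite{SGA}, Exp.\ XV). So $\sigma-1$ has rank at most one for
$\sigma$ in the inertia group, and a Frobenius lift has at most one eigenvalue
of weight greater than $n-1$, counted with multiplicity.

(c) Let $Y$ be a smooth dagger variety over $\Q_q$, affinoid or proper. Its De
Rham cohomology over $\C_q$ is finite-dimensional and Hausdorff. Through the
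Hyodo--Kato isomorphism it carries a Weil--Deligne representation of $\Q_q$,
functorial in $Y$ and compatible with cup products. If $Y$ acquires a smooth
weak formal model over a finite extension, the Frobenius is that of the rigid
cohomology of the special fiber (\cite{CN}, sections 1.1 and 4). For smooth
projective $Y$, this is the Weil--Deligne representation attached to the
$q$-adic \'etale cohomology \cite{Be}.

(d) For smooth projective $Y$, the alternating sum of the traces of an element
of the Weil group lying over a non-negative power of geometric Frobenius is
the same for these representations as for $\ell$-adic cohomology \cite{Oc}.
For a hypersurface, whose non-primitive cohomology is algebraic, the
eigenvalues on primitive cohomology therefore agree.

(e) For a smooth hypersurface, the $q$-adic weight-monodromy conjecture holds
\cite{BKV}: the $j$-th graded piece of the monodromy filtration on $H^{n-1}$
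is pure of weight $n-1+j$.
\smallskip

Suppose now that $q>n$ and $v_q(\Delta(F))=1$. Choose an affine chart
containing the node of the reduction. By (a), Hensel's lemma and the Morse
lemma, there are formal coordinates $u_1,\ldots,u_n$ over $\Z_q$ at the node
in which the dehomogenized equation is $Q(u)-t$, where
$$Q(u)=\sum a_iu_i^2,\qquad a_i\in\Z_q^*,\qquad v_q(t)=1.$$
These are analytic coordinates on the residue polydisc, and there
$$\frac{\Omega}{F^s}=\frac{g(u)\,du}{(Q-t)^s},\qquad
g\in\Z_q[[u]]^*,\quad du=du_1\wedge\cdots\wedge du_n .$$
Consider the dagger affinoid
$$T=\{Q(u)=t,\ |u_i|\leq|q|^{1/2}\}\subset X_F^{an}.$$
Dividing the $u_i$ by $\sqrt t$ identifies $T$ with the dagger generic fiber
of the smooth affine quadric $Q=1$. This is the complement of a smooth divisor
in a smooth projective quadric, so the De Rham cohomology of $T$ agrees with
the algebraic De Rham cohomology of the affine quadric \cite{BC}. Thus
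$H^{n-1}_{DR}(T)$ is the line spanned by the class of $du/dQ$.

\begin{lem}\label{period}
The restriction of $\omega$ to $H^{n-1}_{DR}(T)$ is not zero.
\end{lem}
{\em Proof.} The vector field $\xi=(2Q)^{-1}\sum u_i\partial/\partial u_i$ is
defined near $T$ and satisfies $\xi Q=1$. For an $n$-form $\psi$ on the
polydisc, the residue of $\psi/(Q-t)^s$ is represented by the restriction to
$T$ of $\iota_\xi L_\xi^{s-1}\psi/(s-1)!$. This is continuous in $\psi$, and
$g$ converges beyond the radius $|q|^{1/2}$, so we may compute monomial by
monomial.

For a monomial the computation takes place in algebraic De Rham cohomology,
and can be made by integrating over a real sphere. Monomials with an odd
exponent give zero. Write $(b)_j=b(b+1)\cdots(b+j-1)$. For
$c=(c_1,\ldots,c_n)$ with $\sum c_i=j$, the integral of $u^{2c}du/dQ$ over
$Q=t$ is a constant independent of $c$ and $t$ times
$$\frac{t^{n/2-1+j}}{(n/2)_j}\prod_i a_i^{-c_i}(1/2)_{c_i}.$$
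The integral of the residue of $u^{2c}du/(Q-t)^s$ is obtained by applying
$\partial_t^{s-1}/(s-1)!$. If $g=\sum g_bu^b$, we find
$$\omega|_T=\binom{n/2-1}{s-1}t^{1-s}
\left(\sum_c g_{2c}\,
\frac{t^{j}\prod_i a_i^{-c_i}(1/2)_{c_i}}{(n/2-s+1)_j}\right)
\left[\frac{du}{dQ}\right].$$
The binomial coefficient is non-zero because $2s\leq n$. For $j\geq1$, the
integer $2^j(n/2-s+1)_j$ divides $(n-2s+2j)!$. Its valuation is therefore
strictly less than
$$\frac{n-2s+2j}{q-1}\leq\frac{j(n-2s+2)}{q-1}\leq j.$$
So every term of the sum with $j\geq1$ is divisible by $q$, whereas the term
$g_0$ is a unit. $\Box$

\begin{prop}\label{reflection}
Let $F$ be an integral form with $v_q(\Delta(F))=1$, where $q>n$. There is an
isometry $\gamma$ of $H_F\otimes\C_q$ such that $\gamma-1$ has rank one and
$\gamma\omega\neq\omega$. It can be chosen so that, for every morphism from
$X_F^k$ to a smooth projective variety $Y$ over $\Q$, the map
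$\gamma^{\otimes k}$ preserves the image of $H^{k(n-1)}_{DR}(Y)\otimes\C_q$ in
$H_F^{\otimes k}\otimes\C_q$.
\end{prop}
{\em Proof.} By (c) and Lemma \ref{period}, restriction to $T$ is a surjective
map $\rho$ of Weil--Deligne representations from $H_F\otimes\C_q$ to a line,
and $\rho(\omega)\neq0$.

Suppose $n$ is odd. The line is then the restriction of the primitive
cohomology of the even-dimensional projective quadric $Q(u)=tu_0^2$, which is
spanned by the difference of the two rulings. The rulings are conjugate over
$\Q_q(\sqrt{\pm ta_1\cdots a_n})$, which is ramified. So some element $\gamma$
of inertia acts on the line by $-1$. On $H_F\otimes\C_q$ it has finite order,
and by (b) and (d) at most one eigenvalue different from $1$. It is thus a
reflection with fixed hyperplane $\ker\rho$.

Suppose $n$ is even. The line, being the top cohomology of an odd-dimensional
affine quadric, has weight $n$. By (b) and (d), $\ker\rho$ is the part of
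weight at most $n-1$. By (e), the monodromy operator $N$ has rank one and
kernel $\ker\rho$. Take $\gamma=\exp N$.

In either case the compatibility with cup products and with morphisms to $Y$
follows from (c). $\Box$

\section{Monodromy and transcendence}

Let $U$ be the scheme of forms with invertible discriminant. In this section
$Z$ is a smooth geometrically connected quasi-projective variety over $\Q$,
with a morphism to $U$ whose image is not contained in a single
$\GL_{n+1}$-orbit. We assume that some $x\in Z(\Q)$ maps to an integral form
with $v_q(\Delta)=1$, where $q>n$. Let $H$ be the bundle of primitive
cohomology on $Z$, with its connection.

We recall some consequences of the semisimplicity theorem and the theorem of
the fixed part (\cite{De}, section 4). The Zariski closure $G_x\subset
\GL(H_x)$ of the monodromy has semisimple identity component $G_x^0$, and it
is the subgroup fixing all monodromy invariants in the $H_x^{\otimes k}$.
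These invariants are the image of the cohomology of a smooth compactification,
defined over $\Q$, of the $k$-th fiber power of the family. In particular
$G_x$ is defined over $\Q$, and $G_x^0$ is normalized by the cocharacter giving
the Hodge decomposition. On a summand with finite monodromy, the Hodge
filtration is horizontal.

\begin{prop}\label{big}
The line $\Fil^r$ generates under the connection a sub-variation $W$ of $H$,
defined over $\Q$, on which the cup product is non-degenerate. The space $W_x$
is an isotypic component of $H_x$ for $G_x^0$, and $G_x^0$ acts on it through
the full group $\SO(W_x)$ if $n$ is odd, and $\Sp(W_x)$ if $n$ is even.
\end{prop}
{\em Proof.} Identify the fields $\C_q$ and $\C$, and decompose
$H_x\otimes\C$ into isotypic components for $G_x^0$. Each is compatible with
the Hodge decomposition. Since $\Fil^r$ is a line, it lies in one component
$I$. By continuity this remains true under parallel transport, so $I$ is
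stable under the whole monodromy group.

If $G_x^0$ acted trivially on $I$, then $\Fil^r$ would be horizontal. The map
$Z\to U$ would be everywhere tangent to the orbits, and its image would lie in
one orbit. So $I=I'\otimes I''$, with $I'$ irreducible of dimension at least
two and trivial action on $I''$.

The isometry $\gamma$ of Proposition \ref{reflection} preserves the spaces of
invariant tensors. It therefore normalizes $G_x^0$ and permutes the isotypic
components. The non-trivial components have dimension at least two and
$\gamma-1$ has rank one, so each component is preserved, and $\gamma$ acts
non-trivially on exactly one of them. That one is $I$, since
$\gamma\omega\neq\omega$. As $\gamma$ also acts non-trivially on the component
dual to $I$, the form is non-degenerate on $I$.

On $I$ we can write $\gamma=\gamma'\otimes\gamma''$. Here $\gamma'$ is not a
scalar, for otherwise the rank of $\gamma-1$ would be divisible by $\dim I'$.
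Putting $\gamma''$ in triangular form, we see that the rank of $\gamma-1$ is
at least $\dim I''$. Hence $I$ is irreducible. An irreducible semisimple Lie
subalgebra of $\mathrm{End}(I)$ normalized by a pseudo-reflection is
$\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ (\cite{Ka}, Thm.\ 1.4).
Ours preserves the cup product, so it is the full Lie algebra of that form.
Finally, by irreducibility the local system $I$ is generated by $\Fil^r$, so
the corresponding bundle $W$ is defined over $\Q$. $\Box$

\medskip
Let $h_i=\mathrm{rank}\,\gr^iW$. We have $h_i=h_{-i}$ and $h_r=1$. No $h_i$
with $|i|<r$ vanishes, since $\Fil^{i+1}W$ would then be horizontal by
Griffiths transversality. In particular $W$ has rank at least $15$, and the
group $G=\SO(W_x)$ or $\Sp(W_x)$ is almost simple. Let $\Fl$ be the variety of
self-dual filtrations of $W_x$ with the dimensions $h_i$. Let $\Phi$ denote
any local branch of the period map from $Z(\C)$ to $\Fl$. Its differential
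attains its maximal rank $m$ on a Zariski open set, and $m\geq1$.

We use the Ax--Schanuel theorem (\cite{BT}, Thm.\ 1.1) in the following form.

\smallskip
(AS) {\em Let $Z'\to Z_\C$ be a morphism from a smooth connected variety over
which the connected monodromy group of $W$ is still $G$. Let $Y\subset\Fl$ be
closed, and let $\cC\subset Z'$ be an irreducible analytic germ with
$\Phi(\cC)\subset Y$ and $\codim_{Z'}\cC<\codim_{\Fl}Y$. Then $\cC$ is not
Zariski dense in $Z'$.}
\smallskip

The theorem is stated in \cite{BT} for the flag variety of the connected
monodromy group of the integral variation $H$. That variety is a fiber bundle
over $\Fl$, and one applies the theorem to the inverse image of $Y$.

\begin{lem}\label{numbers}
We have $h_i\geq m$ for $|i|<r$.
\end{lem}
{\em Proof.} We may assume $-r<i\leq0$. Trivialize $W$ horizontally on a ball,
and map the total space of $\Fil^{i+1}W$ to $W_x$. By transversality, the
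differential of this map has image in $\Fil^i$. Choose a general point $(z,v)$
of the total space, near which the map has constant rank, with $z$ Hodge
generic and $d\Phi$ of rank $m$ at $z$. The fiber through $(z,v)$ projects
isomorphically to a smooth germ
$$\cC=\{z':v\in\Fil^{i+1}_{z'}\},\qquad \codim_Z\cC\leq h_i.$$

Let $Y\subset\Fl$ be the locus where $v\in\Fil^{i+1}$. The group $G$ is
transitive on the non-zero vectors with given $(v,v)$. Hence $Y$ has
codimension $\dim W_x/\Fil^{i+1}=h_i+\sum_{j<i}h_j$, except that we must
subtract one when the form is symmetric and $i=0$. In all cases
$\codim Y>h_i$.

Let $Z'$ be a resolution of the Zariski closure of $\cC$. That closure
contains $z$, so $Z'$ has the same generic Mumford--Tate group as $Z$. The
connected monodromy group of $Z'$ is normal in this group (\cite{An1}, Thm.\
1). Its image in $G$ is therefore $G$ or trivial. The first alternative
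contradicts (AS). So $W$ has finite monodromy on $Z'$, and $\Phi$ is constant
on $\cC$. This gives $m\leq\codim_Z\cC\leq h_i$. $\Box$

\medskip
Now let $p$ be a prime and $B\subset Z_{\Q_p}^{an}$ a closed polydisc
containing $x$ on which $W$ has a basis of horizontal sections. Parallel
transport of the Hodge filtration defines a rigid analytic map
$\Phi_p:B\to\Fl$.

\begin{prop}\label{sparse}
If $Y\subset\Fl_{\Qpb}$ is closed of codimension at least $m$, then
$\Phi_p^{-1}(Y)$ is not Zariski dense in $Z$.
\end{prop}
{\em Proof.} We begin with the complex analogue. Suppose that a local
irreducible component $\cC$ of $\Phi^{-1}(Y)$ is Zariski dense. At a general
point of $\cC$ the differential of $\Phi$ has rank $m$, and $\cC$ contains the
germ of the fiber of $\Phi$. So $\codim\cC\leq m$. Strict inequality
contradicts (AS). In the case of equality $\Phi(\cC)$ is a point, and this
also contradicts (AS), since $\dim\Fl>m$.

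We pass to the $p$-adic statement as in \cite{LV}, section 9. Over a finite
extension of $\Q_p$, the analytic set $\Phi_p^{-1}(Y)$ has finitely many
irreducible components. Take a $\Qpb$-point $z$ on one of them, and identify
$\Qpb$ with $\C$. The formal expansions of $\Phi_p$ and $\Phi$ at $z$ come
from the formal solutions of the same connection, so they differ by a constant
isometry. The formal completion of $\Phi_p^{-1}(Y)$ at $z$ is thus that of
$\Phi^{-1}(Y')$, for a translate $Y'$ of $Y$. By the complex case, its
reduction lies in a proper algebraic subset of $Z$. The irreducible component
we chose then lies in the same subset. $\Box$

\section{Integral points and the $p$-adic period map}

Let $\Sigma$ be as in Theorem 2. We may enlarge $S$ so that it contains $2$.
For $F\in\Sigma$ and $\ell\notin S$, geometric Frobenius at $\ell$ acts on the
primitive cohomology of $X_F$ with a characteristic polynomial $P_\ell\in
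\Z[T]$, pure of weight $n-1$. It is the same for \'etale cohomology at any
prime other than $\ell$ and for crystalline cohomology \cite{KM}. There are
only finitely many semisimple $2$-adic Galois representations of given
dimension, unramified outside $S$, with integral Frobenius polynomials of
given weight (\cite{Fa}; \cite{LV}, Lemma 2.3). After partitioning $\Sigma$
into finitely many sets, we may therefore assume that no $P_\ell$ depends on
$F$.

Let $\nu(\ell)$ be the number of distinct roots of $P_\ell$ modulo roots of
unity. Choose $p\notin S$ for which $\nu(p)$ is as large as possible. Write
$V_F$ for the primitive part of $H^{n-1}(X_{F,\overline{\Q}},\Qpb)$. By
Chebotarev's theorem its semisimplification does not depend on $F$. It is
crystalline at $p$, and $\Dcr(V_F)=H_F\otimes\Qpb$, with its Hodge filtration
and its linear Frobenius $\phi$.

Suppose that $Z\to U$ is as in section 3 and that $x\in Z(\Q)$ maps to
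$F\in\Sigma$. We write $V_x=V_F$, and from now on $H_x$ and $W_x$ have
coefficients in $\Qpb$. The projector onto $W_x$ is not known to be algebraic,
so the next lemma needs a proof.

\begin{lem}\label{galois}
There is a direct summand $V'_x$ of $V_x$, stable under
$\mathrm{Gal}(\overline{\Q}/\Q)$, with $\Dcr(V'_x)=W_x$.
\end{lem}
{\em Proof.} Let $E\subset\mathrm{End}(V_x)$ be the commutant of the geometric
monodromy group of $Z$. It is a semisimple algebra stable under the Galois
group. The Galois group permutes its primitive central idempotents, that is,
the isotypic components of $V_x$.

Consider the action on the finite set of components of dimension at least two.
It is unramified outside $S\cup\{p\}$. It is unramified at $p$, because the
center of $E$ is a crystalline representation with finite image. At a prime of
$S$, an element $\sigma$ of inertia has $\sigma-1$ of rank at most one by (b),
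so it cannot move such a component. Since $\Q$ has no non-trivial extension
unramified at all finite primes, every one of these components is Galois
stable.

Up to a twist, $E$ is the space of monodromy invariants in $V_x^{\otimes2}$,
and so it is the image of the cohomology of the compactified fiber square of
the family. The crystalline comparison isomorphism is functorial and respects
cup products. Hence $\Dcr(E)$ is the commutant of $G_x$ in
$\mathrm{End}(H_x)$, and the comparison matches the isotypic components of
$V_x$ with those of $H_x$, preserving dimensions. By Proposition \ref{big},
$W_x$ is an isotypic component for $G_x$, of dimension at least two. Let
$V'_x$ be the corresponding component. $\Box$

\begin{lem}\label{grading}
There is a grading $W_x=\bigoplus W_i$ with $\dim W_i=h_i$ and $W_i\perp W_j$
unless $i+j=0$, in which each $W_i$ is a sum of generalized eigenspaces of
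$\phi$.
\end{lem}
{\em Proof.} Let $\Gamma$ be the Zariski closure of the image of the Galois
group in $\GL(V_x)$. We claim that no element of $\Gamma^0$ has more than
$\nu(p)$ distinct eigenvalues. Otherwise such elements form a non-empty
Zariski open subset of $\Gamma^0$. It meets the open subgroup of the Galois
image that acts trivially modulo $p^2$ on a stable lattice. By Chebotarev's
theorem the intersection contains a Frobenius element at some
$\ell\notin S\cup\{p\}$. No ratio of its eigenvalues is a non-trivial root of
unity, so $\nu(\ell)>\nu(p)$, contrary to the choice of $p$.

Let $\cG\subset\GL(H_x)$ be the Tannakian group of the admissible filtered
$\phi$-module $H_x$. It contains $\phi$, and it preserves $W_x$ and, up to
scalars, the cup product. The Hodge filtration is split by a cocharacter of
$\cG$ (\cite{Sa}, IV.2.4). As $\Dcr$ is a tensor equivalence, some linear
isomorphism $H_x\simeq V_x$ carries $\cG$ to the Zariski closure of the
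decomposition group at $p$, and hence into $\Gamma$.

Some power $\phi_{ss}^k$ of the semisimple part of $\phi$ lies in a maximal
torus of $\cG^0$. It has at least $\nu(p)$ distinct eigenvalues, while by the
claim the torus has at most $\nu(p)$ distinct weights on $H_x$. So the weight
spaces are exactly the eigenspaces of $\phi_{ss}^k$. A conjugate of the Hodge
cocharacter takes values in this torus. Its weight spaces on $W_x$, with
indices shifted by $(n-1)/2$, give the required grading. $\Box$

\medskip
{\em Proof of Theorem 2.} Suppose that $\Sigma$ is not contained in finitely
many orbits. Then its Zariski closure in $U_\Q$ has an irreducible component
that is not contained in one orbit. Having a dense set of rational points,
this component is geometrically irreducible. Let $Z$ be a projective
resolution of it over $\Q$. We replace $\Sigma$ by the dense set of its points
over which the resolution is an isomorphism, and regard it as a subset of
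$Z(\Q)$. Section 3 applies to $Z$.

Since $Z\to U_\Q$ is proper and $U(\Z_p)$ is compact, $\Sigma$ lies in a
compact subset of $Z(\Q_p)$. Cover this subset by finitely many closed
polydiscs, each mapping into a single residue class of $U$, and each so small
that the connection is trivial on it. For one of them, say $B$, the set
$\Sigma\cap B$ is Zariski dense. Fix $x\in\Sigma\cap B$. For any other
$y\in\Sigma\cap B$, both $H_y$ and $H_x$ are the primitive crystalline
cohomology of the same special fiber. This identification is given by parallel
transport (\cite{LV}, section 3), so it carries $W_y$ to $W_x$. Thus
$$\Dcr(V'_y)\simeq(W_x,\phi,\Phi_p(y)).$$
The semisimplification of $V'_y$ is a summand of a fixed semisimple
representation. It is therefore isomorphic to a fixed $V'$ for all $y$ in a
Zariski dense subset $\Sigma'\subset\Sigma\cap B$.

Grade $W_x$ as in Lemma \ref{grading}. By Lemma \ref{numbers}, the hypotheses
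(\ref{hodge}) of section 1 hold. Every $\phi$-stable subspace is graded. More
generally, the grading of a subquotient is determined by the eigenvalues of
$\phi$, so isomorphisms of $\phi$-modules preserve it.

Let $y\in\Sigma'$, and let $V''\subset V'_y$ be a subrepresentation of
$\mathrm{Gal}(\overline{\Q}/\Q)$. The character $\det V''$ is unramified
outside $S\cup\{p\}$ and crystalline at $p$. By class field theory it is
$\chi^{-j}$ times a character of finite order, where $\chi$ is the cyclotomic
character and $j$ is the sum of the unshifted Hodge indices of $\Dcr(V'')$.
Purity gives $2j=(n-1)\dim V''$. In other words, $\Dcr(V'')$ has degree zero
for the filtration $\Phi_p(y)$.

Applying $\Dcr$ to a composition series of $V'_y$, we obtain a flag of graded
subspaces of $W_x$ of degree zero. The direct sum of its successive quotients
is isomorphic to $M=\Dcr(V')$. Hence
$$\Phi_p(\Sigma')\subset Y_M.$$
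By Proposition \ref{fiber}, the closure of $Y_M$ has codimension at least $m$.
By Proposition \ref{sparse}, $\Sigma'$ is not Zariski dense in $Z$. This is a
contradiction. $\Box$

\medskip
{\em Proof of Theorem 1.} Let $S$ be the set of primes dividing $D$. By (a),
the forms of discriminant $D$ satisfy the hypotheses of Theorem 2, so they lie
in finitely many $\GL_{n+1}(\C)$-orbits. A linear substitution $g$ multiplies
$\Delta$ by $(\det g)^{d(d-1)^n}$. The forms of discriminant $D$ in one such
orbit therefore make up finitely many $\SL_{n+1}(\C)$-orbits, and these are
closed because smooth forms are stable. By the theorem of Borel and
Harish-Chandra (\cite{BHC}, Thm.\ 6.9), the integral points of a closed orbit
fall into finitely many $\SL_{n+1}(\Z)$-classes. $\Box$

\end{document}
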